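\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\bRic}{\overline{\operatorname{Ric}}}
\newcommand{\bRm}{\overline{\operatorname{Rm}}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{prob}[prop]{Problem}

\begin{document}

\title[A nonlinear trace Harnack inequality]{On a nonlinear trace Harnack inequality for the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The linear trace Harnack inequality of Chow and Hamilton concerns infinitesimal enlargements of a nonnegatively curved Ricci flow. In this paper, we show that it is the linearization of a sharp inequality between two Ricci flows. The inequality holds along any $1$-Lipschitz harmonic map heat flow into a Ricci flow with nonnegative complex sectional curvature. The domain may have any dimension and topology, and its curvature needs no sign. We also show that, for strict contractions, equality at one point forces the domain to be an expanding gradient Ricci soliton. As applications, we obtain a comparison theorem for the forward $\mathcal L$-length and a characterization of steady solitons among ancient solutions.
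\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hamilton's Harnack inequality \cite{H1} is one of the main tools for studying Ricci flows with nonnegative curvature operator. Its equality case identifies limits of such flows as steady or expanding solitons \cite{H2,CZ}. Brendle \cite{Br} extended the inequality to flows with nonnegative complex sectional curvature.

Chow and Hamilton \cite{CH} found that the trace form of the inequality belongs to a much larger family. Let $h(t)$, $t\in[0,T]$, be a Ricci flow with nonnegative curvature operator on a closed manifold. Let $k(t)\ge0$ be a symmetric $2$-tensor solving the Lichnerowicz heat equation $\partial_tk=\Delta_Lk$. Their \textbf{linear trace Harnack inequality} says that, for every vector $U$,
\begin{align}\label{linear}
\dv\dv k+\langle\Ric,k\rangle+2\dv k(U)+k(U,U)+\frac{\tr k}{2t}\ge0.
\end{align}
The choice $k=\Ric$ gives Hamilton's trace inequality. Ni and Tam \cite{NT} proved a K\"ahler version and applied it to plurisubharmonic functions. Chow and Chu \cite{CC} explained \eqref{linear} in terms of space-time and the linearized Ricci--DeTurck flow. For further inequalities of this kind, see \cite{CK,CT}.

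The Lichnerowicz heat equation is the linearized Ricci flow, so $k\ge0$ represents a Ricci flow which is infinitesimally larger than $h(t)$. This leads to the following problem, which is implicit in \cite{CH,CC}.

\begin{prob}\label{problem}
Is \eqref{linear} the linearization of a Harnack inequality which holds for every Ricci flow $g(t)$ with $g(0)\ge h(0)$?
\end{prob}

The difficulty is that $g(0)\ge h(0)$ says nothing about the curvature of $g(t)$, so none of the inequalities above applies to this flow. What is known is a comparison of the metrics. Following Bamler and Brendle \cite{BB} and Lee and Tam \cite{LT}, one relates the two flows by the harmonic map heat flow, which stays $1$-Lipschitz if the target has nonnegative sectional curvature. Flower, Lee and Schulze \cite{FLS} recently used this fact to prove uniqueness theorems for singular initial data. To our knowledge, no corresponding Harnack inequality has appeared.

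We answer Problem \ref{problem} affirmatively, and we allow the two flows to live on different manifolds. We first fix the setting. From now on, $(M^n,g(t))$ and $(N^m,h(t))$ are complete connected Ricci flows on a common time interval. Their curvatures, together with all covariant derivatives, are bounded on compact subintervals. Curvature quantities of $h(t)$ carry a bar, and $\Box=\partial_t-\Delta_{g(t)}$. Our only sign condition is that
\begin{align}\label{PIC2}
(N,h(t))\text{ has nonnegative complex sectional curvature.}
\end{align}
This holds if the curvature operator is nonnegative, and it implies that the sectional curvature is nonnegative.

\begin{defi}\label{def-contraction}
A smooth family of maps $F(\cdot,t):M\to N$ is a \textbf{contraction} of Ricci flows if
\begin{align*}
\partial_tF=\Delta_{g(t),h(t)}F,\qquad F^*h(t)\le g(t),
\end{align*}
and all covariant derivatives of $dF$ are bounded on compact time intervals. It is a \textbf{strict contraction} if $F^*h(t)<g(t)$ everywhere.
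\end{defi}

Contractions exist in abundance. If $M$ and $N$ are closed and \eqref{PIC2} holds, then every smooth $1$-Lipschitz map between the initial metrics generates one (Proposition \ref{prop-existence}). Any smooth map becomes $1$-Lipschitz once the domain is scaled up.

We measure the failure of $F$ to be an isometry by the functions
\begin{align}\label{ab}
a=\tfrac12\big(n-|dF|^2\big),\qquad b=\bar R\circ F-\tr_gF^*\bRic.
\end{align}
Let $P_{s,t}$ denote the solution operator of $\Box u=0$ from time $s$ to time $t$.

\begin{defi}\label{def-potential}
The \textbf{potential} of a contraction defined for $t\in(0,T]$ is
\begin{align*}
w(\cdot,t)=\frac1t\int_0^tP_{r,t}\big[rb(\cdot,r)+a(\cdot,r)\big]\,dr.
\end{align*}
\end{defi}

Under \eqref{PIC2}, the number $\Lambda=\sup t\bar R$ is finite, $w$ is smooth, and $0\le w\le\frac n2+\Lambda$ (Lemma \ref{lem-potential}). Our main result is the following.

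\begin{theo}\label{theo-main}
Let $F:(M,g(t))\to(N,h(t))$, $t\in(0,T]$, be a contraction with potential $w$, and assume \eqref{PIC2}. Then, for every $V\in TM$,
\begin{align}\label{harnack}
Z(V):={}&|V|_g^2+R-|dF(V)+\partial_tF|_h^2-\bar R\circ F\\
&+2\big(\partial_tw+dw(V)\big)+\frac wt\ \ge\ 0.\notag
\end{align}
\end{theo}

The next theorem shows that \eqref{harnack} solves Problem \ref{problem}.

\begin{theo}\label{theo-linearization}
Let $h(t)$, $t\in[0,T]$, be a Ricci flow on a closed manifold $M$ satisfying \eqref{PIC2}.

(1) If $g(t)$, $t\in[0,T]$, is any Ricci flow on $M$ with $g(0)\ge h(0)$, then the harmonic map heat flow starting at the identity exists on $[0,T]$ and satisfies \eqref{harnack}.

(2) Let $k(t)\ge0$ solve $\partial_tk=\Delta_Lk$, and take $g(0)=h(0)+\varepsilon k(0)$. For small $\varepsilon$, regard $Z$ as a function of $U=dF(V)+\partial_tF$. Then $Z$ vanishes at $\varepsilon=0$, and its $\varepsilon$-derivative there is the left-hand side of \eqref{linear}.
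\end{theo}

At the other extreme, if $N$ is a point, then $w=\frac n2$ and \eqref{harnack} becomes the familiar bound $R\ge-\frac n{2t}$. Thus this bound and Hamilton's trace inequality are two limiting cases of one inequality. As in both of these cases, equality detects solitons.

\begin{theo}\label{theo-equality}
In Theorem \ref{theo-main}, suppose that $F$ is a strict contraction and that $Z(V)=0$ for one vector $V$ at one point $(x_1,t_1)$. Then, for each $t\le t_1$, there is a function $f$ on $M$ with
\begin{align*}
\Ric+\frac{g}{2t}=\nabla^2f.
\end{align*}
That is, $(M,g(t))$ is an expanding gradient Ricci soliton.
\end{theo}

A converse is given in Proposition \ref{prop-converse}.

The integrated form of \eqref{harnack} has a simple meaning. Feldman, Ilmanen and Ni \cite{FIN} introduced the forward version of Perelman's $\mathcal L$-length \cite{Pe},
\begin{align*}
\mathcal L_+^g(\gamma)=\int_{t_1}^{t_2}\sqrt t\,\big(|\gamma'|_g^2+R\big)\,dt.
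\end{align*}
This length involves the scalar curvature, while the condition $F^*h\le g$ involves no derivatives of the metrics. Nevertheless, $F$ contracts it up to boundary terms.

\begin{cor}\label{cor-length}
In Theorem \ref{theo-main}, let $\gamma:[t_1,t_2]\to M$ be a smooth curve with $0<t_1<t_2\le T$, and put $\bar\gamma(t)=F(\gamma(t),t)$. Then
\begin{align*}
\mathcal L_+^h(\bar\gamma)\le\mathcal L_+^g(\gamma)+2\sqrt{t_2}\,w(\gamma(t_2),t_2)-2\sqrt{t_1}\,w(\gamma(t_1),t_1).
\end{align*}
In particular, $\mathcal L_+^h(\bar\gamma)\le\mathcal L_+^g(\gamma)+(n+2\Lambda)\sqrt{t_2}$. If $m=n$ and $F^*h\ge(1-\varepsilon)g$ on $M\times(0,t_2]$, then the last term may be multiplied by $\varepsilon$.
\end{cor}

The error term here does not depend on any curvature bound for $g(t)$. For ancient solutions, the terms containing $1/t$ disappear.

\begin{theo}\label{theo-ancient}
Let $F:(M,g(t))\to(N,h(t))$, $t\in(-\infty,0]$, be a contraction, and assume \eqref{PIC2}. Suppose that $w_\infty(\cdot,t)=\int_{-\infty}^tP_{r,t}[b(\cdot,r)]\,dr$ is locally bounded. Then, for every $V\in TM$,
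\begin{align}\label{harnack-ancient}
|V|_g^2+R+2\big(\partial_tw_\infty+dw_\infty(V)\big)\ge|dF(V)+\partial_tF|_h^2+\bar R\circ F.
\end{align}
If $F$ is strict and equality holds for one vector at one point $(x_1,t_1)$, then the universal cover of $(M,g(t))$ is a steady gradient Ricci soliton for all $t\le t_1$.
\end{theo}

The simplest target, $N=\mathbb R$, already gives an analogue of Hamilton's theorem on eternal solutions \cite{H2} with no sign condition on the curvature.

\begin{cor}\label{cor-heat}
Let $(M,g(t))$, $t\le0$, be a complete ancient Ricci flow with bounded curvature on compact time intervals. If $\Box u=0$ and $|\nabla u|\le1$, then
\begin{align}\label{heat}
(\Delta u)^2\le R\,\big(1-|\nabla u|^2\big).
\end{align}
If $|\nabla u|<1$ everywhere and equality holds at one point $(x_1,t_1)$, then for each $t\le t_1$ there is a constant $\lambda$ with $\Ric=\lambda\nabla^2u$. Conversely, if $g(t)$ is the flow of a steady gradient soliton $\Ric=\nabla^2f$ with $R+|\nabla f|^2=1$, then $u=f+t$ gives equality everywhere.
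\end{cor}

One may compare \eqref{heat} with the estimate of Bamler and Zhang \cite{BZ}, who bounded the Laplacian of a bounded solution of the heat equation in terms of the scalar curvature.

We now describe the proof of Theorem \ref{theo-main}. Its outline is that of Chow and Hamilton \cite{CH}: we extend $V$ so that $\nabla V=\Ric+\frac g{2t}$ at a point, and we use the matrix Harnack inequality. The form of $Z$ is suggested by the space-time picture of \cite{CC} and by the canonical expanding solitons of Cabezas-Rivas and Topping \cite{CT}. Formally, \eqref{harnack} says that $F$ extends to a $1$-Lipschitz map between two such solitons. The main point is the exact identity
\begin{align*}
\Big(\Box+\frac2t\Big)Z=2|E|^2+2\langle\beta,H\rangle
\end{align*}
of Theorem \ref{theo-identity}. Here $E$ is a derivative of $dF$, the tensor $\beta$ is nonnegative because $F$ is $1$-Lipschitz, and $H$ is the matrix Harnack expression of the \emph{target}. All terms containing the curvature of the domain cancel.

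We stress that \eqref{harnack} is a relative inequality. It does not give a Harnack inequality for the curvature of an arbitrary Ricci flow by itself, and we make no claim on that problem.

Section \ref{section-evolution} collects the evolution equations of a contraction, and Section \ref{section-identity} derives the identity above. Theorem \ref{theo-main} and Corollary \ref{cor-length} are proved in Section \ref{section-inequality}, and Theorem \ref{theo-equality} in Section \ref{section-equality}. The remaining results are proved in Section \ref{section-final}. The appendix recalls the existence of contractions.

\section{Evolution equations for a contraction}\label{section-evolution}

In this section, we compute the heat operator of $dF$ and of $\partial_tF$. Our sign convention is that $\langle\bRm(X,W)W,X\rangle$ is the sectional curvature of an orthonormal pair $X,W$. We use orthonormal frames $\{e_i\}$ on $M$ and $\{\bar e_p\}$ on $N$, and we sum over repeated indices. Tensors on $N$ are always evaluated along $F$. Put
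\begin{align*}
A=dF,\qquad A_i=A(e_i),\qquad B=\nabla dF,\qquad Y=\partial_tF=B(e_i,e_i),
\end{align*}
and define
\begin{align*}
\alpha=g-F^*h,\qquad \beta=\bar e_p\otimes\bar e_p-A_i\otimes A_i.
\end{align*}
The singular values of $A$ are at most $1$. Hence $\alpha\ge0$ and $0\le\beta\le h^{-1}$. The functions in \eqref{ab} are
\begin{align*}
a=\tfrac12\tr_g\alpha,\qquad b=\langle\beta,\bRic\rangle.
\end{align*}
For $\xi\in F^*TN$, we write $\mathcal R(\xi)=\beta^{pq}\,\bRm(\xi,\bar e_p)\bar e_q$.

We use the time derivatives of Uhlenbeck's trick. For sections $V$ of $TM$ and $\xi$ of $F^*TN$, let
\begin{align*}
D_tV=\partial_tV-\Ric(V),\qquad D_t\xi=\nabla_t\xi-\bRic(\xi),
\end{align*}
where $(\nabla_t\xi)^l=\partial_t\xi^l+\bar\Gamma^l_{pq}Y^p\xi^q$ in coordinates. These derivatives preserve $g(t)$ and $h(t)$. On tensors, $\Box$ means $D_t-\Delta$. Recall that every function $u$ on $M$ satisfies
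\begin{align}\label{commute}
\Box\,du=d\,\Box u,\qquad \Box\,\partial_tu=\partial_t\Box u+2\langle\Ric,\nabla^2u\rangle.
\end{align}

\begin{lem}\label{lem-evolution}
For $X\in TM$, $\xi\in F^*TN$ and any time-dependent function $\chi$ on $N$, we have
\begin{align}
(D_tA)(X)&=\nabla_XY+A(\Ric X)-\bRic(AX),\label{DtA}\\
(\Box A)(X)&=-\mathcal R(AX),\label{boxA}\\
\langle\Box Y,\xi\rangle&=\big\langle2B(e_i,\Ric e_i)-\mathcal R(Y),\xi\big\rangle\label{boxY}\\
&\quad+\beta^{pq}\big(2\nabla_p\bRic(\bar e_q,\xi)-\nabla_\xi\bRic_{pq}\big),\notag\\
\Box(\chi\circ F)&=(\partial_t\chi-\Delta_h\chi)\circ F+\langle\beta,\nabla^2\chi\rangle.\label{boxchi}
\end{align}
\end{lem}

\begin{proof}
If $X$ is independent of time, then $\nabla_t(AX)=\nabla_XY$. This gives \eqref{DtA}. The Bochner formula for maps is
\begin{align*}
(\Delta A)(X)=\nabla_XY+A(\Ric X)-\bRm(AX,A_i)A_i.
\end{align*}
Subtracting it from \eqref{DtA}, we obtain \eqref{boxA}.

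To prove \eqref{boxY}, we differentiate
\begin{align*}
Y^l=g^{ij}\big(\partial_i\partial_jF^l-\Gamma_{ij}^k\partial_kF^l+\bar\Gamma^l_{pq}\partial_iF^p\partial_jF^q\big)
\end{align*}
in time. There are four contributions to $\nabla_tY$. The variation of $F$ gives the Jacobi operator $\Delta Y+\bRm(Y,A_i)A_i$. The variation of $g^{ij}$ gives $2B(e_i,\Ric e_i)$. The variation of $\Gamma$ gives nothing, since $g^{ij}\partial_t\Gamma^k_{ij}=0$ by the contracted Bianchi identity. The same identity on $N$ shows that the variation of $\bar\Gamma$ gives
\begin{align*}
(\partial_t\bar\Gamma)(A_i,A_i)=-\beta^{pq}(\partial_t\bar\Gamma)(\bar e_p,\bar e_q).
\end{align*}
Moreover,
\begin{align*}
\langle(\partial_t\bar\Gamma)(\bar e_p,\bar e_q),\xi\rangle=-\nabla_p\bRic(\bar e_q,\xi)-\nabla_q\bRic(\bar e_p,\xi)+\nabla_\xi\bRic_{pq}.
\end{align*}
Since $D_tY=\nabla_tY-\bRic(Y)$, formula \eqref{boxY} follows.

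Finally, \eqref{boxchi} follows from $\partial_t(\chi\circ F)=\partial_t\chi+d\chi(Y)$ and $\Delta(\chi\circ F)=\nabla^2\chi(A_i,A_i)+d\chi(Y)$.
\end{proof}

\section{The evolution of the Harnack quantity}\label{section-identity}

In this section, we prove the identity on which all our results depend. To treat ancient solutions at the same time, we let $\theta$ be either $\frac1{t-s}$, for a constant $s$, or $0$. In both cases $\theta'=-\theta^2$. Let $w$ be any smooth solution of
\begin{align}\label{w-equation}
\Box w=b+\theta(a-w).
\end{align}
Given a vector field $V$ on $M$, we write $\dot u=\partial_tu+du(V)$ and set
\begin{align*}
U&=AV+Y,\qquad E=D_tA+\nabla_VA,\\
Z_\theta(V)&=|V|^2+R-|U|^2-\bar R+2\dot w+\theta w,\\
\Omega_\theta(V)&=|V|^2+R+\tfrac n2\theta.
\end{align*}
Hamilton's matrix Harnack expression on $N$ is the symmetric tensor
\begin{align}\label{H}
H_\theta(U)_{pq}={}&D_t\bRic_{pq}-\tfrac12\nabla_p\nabla_q\bar R-(\bRic^{\,2})_{pq}+\tfrac\theta2\bRic_{pq}\\
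&+2\nabla_U\bRic_{pq}-\nabla_p\bRic(\bar e_q,U)-\nabla_q\bRic(\bar e_p,U)\notag\\
&+\langle\bRm(U,\bar e_p)\bar e_q,U\rangle.\notag
\end{align}
Here $D_t\bRic=\partial_t\bRic+2\bRic^{\,2}$ is the Uhlenbeck derivative on $N$.

\begin{theo}\label{theo-identity}
At any space-time point where
\begin{align}\label{extension}
\nabla V=\Ric+\tfrac\theta2g,\qquad\Box V=-\theta V,
\end{align}
we have $(\Box+2\theta)\Omega_\theta(V)=0$ and
\begin{align}\label{identity}
(\Box+2\theta)Z_\theta(V)=2|E|^2+2\langle\beta,H_\theta(U)\rangle.
\end{align}
\end{theo}

We treat separately the terms of $Z_\theta$ coming from the target and from the potential.

\begin{lem}\label{lem-target}
At a point where \eqref{extension} holds,
\begin{align*}
-(\Box+2\theta)\big(|U|^2+\bar R\big)={}&2|E|^2+2\langle\beta,H_\theta(U)\rangle\\
&-2\dot b-2\theta\dot a-3\theta b+\tfrac{\theta^2}2|A|^2.
\end{align*}
\end{lem}

\begin{proof}
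By \eqref{boxA}, \eqref{extension} and $B(e_i,e_i)=Y$,
\begin{align*}
\Box(AV)&=(\Box A)V+A(\Box V)-2B(e_i,\nabla_iV)\\
&=-\mathcal R(AV)-\theta U-2B(e_i,\Ric e_i).
\end{align*}
When we add \eqref{boxY}, the terms $B(e_i,\Ric e_i)$ cancel. Since $\Box|U|^2=2\langle\Box U,U\rangle-2|\nabla U|^2$, we get
\begin{align}\label{target-1}
-(\Box+2\theta)|U|^2={}&2|\nabla U|^2+2\langle\mathcal R(U),U\rangle\\
&-2\beta^{pq}\big(2\nabla_p\bRic(\bar e_q,U)-\nabla_U\bRic_{pq}\big).\notag
\end{align}

Next, we compute $\nabla U$. Write $E_i=E(e_i)$. By \eqref{DtA}, \eqref{extension} and the symmetry of $B$,
\begin{align}\label{gradU}
\nabla_iU=B(e_i,V)+A(\nabla_iV)+\nabla_iY=E_i+\bRic(A_i)+\tfrac\theta2A_i.
\end{align}
Therefore,
\begin{align}\label{target-2}
2|\nabla U|^2={}&2|E|^2+4\bRic(E_i,A_i)+2\theta\langle E,A\rangle\\
&+2|\bRic|^2-2\langle\beta,\bRic^{\,2}\rangle+2\theta(\bar R-b)+\tfrac{\theta^2}2|A|^2.\notag
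\end{align}
The operator $D_t+\nabla_V$ sends $A$ to $E$, and hence $\beta$ to $-E_i\otimes A_i-A_i\otimes E_i$. It sends $\bRic\circ F$ to $D_t\bRic+\nabla_U\bRic$. It follows that
\begin{align}\label{target-3}
\langle E,A\rangle=-\dot a,\qquad2\bRic(E_i,A_i)=\langle\beta,D_t\bRic+\nabla_U\bRic\rangle-\dot b.
\end{align}
Finally, \eqref{boxchi} gives
\begin{align}\label{target-4}
-(\Box+2\theta)\bar R=-2|\bRic|^2-\langle\beta,\nabla^2\bar R\rangle-2\theta\bar R.
\end{align}

Add \eqref{target-1} and \eqref{target-4}, and substitute \eqref{target-2} and \eqref{target-3}. The terms $2|\bRic|^2$ and $2\theta\bar R$ cancel. The result is
\begin{align*}
2|E|^2+2\langle\beta,H_0(U)\rangle-2\dot b-2\theta\dot a-2\theta b+\tfrac{\theta^2}2|A|^2.
\end{align*}
Since $2\langle\beta,H_\theta(U)\rangle=2\langle\beta,H_0(U)\rangle+\theta b$, this is the asserted formula.
\end{proof}

\begin{lem}\label{lem-w}
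At a point where \eqref{extension} holds,
\begin{align*}
(\Box+2\theta)(2\dot w+\theta w)=2\dot b+2\theta\dot a+3\theta b+\theta^2a.
\end{align*}
\end{lem}

\begin{proof}
Let $\sigma=\Box w$. By \eqref{commute} and \eqref{extension},
\begin{align*}
\Box\dot w&=\dot\sigma+2\langle\Ric,\nabla^2w\rangle+dw(\Box V)-2\langle\nabla^2w,\nabla V\rangle\\
&=\dot\sigma-\theta\big(dw(V)+\Delta w\big)\\
&=\dot\sigma-\theta(\dot w-\sigma).
\end{align*}
By \eqref{w-equation}, we have $\dot\sigma=\dot b+\theta(\dot a-\dot w)-\theta^2(a-w)$. Hence
\begin{align*}
(\Box+2\theta)\dot w=\dot\sigma+\theta\dot w+\theta\sigma=\dot b+\theta\dot a+\theta b.
\end{align*}
We also have $(\Box+2\theta)(\theta w)=\theta\sigma+\theta^2w=\theta b+\theta^2a$. These two formulas give the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-identity}]
Since $\Box R=2|\Ric|^2$, condition \eqref{extension} gives
\begin{align*}
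(\Box+2\theta)\big(|V|^2+R\big)=-2\big|\Ric+\tfrac\theta2g\big|^2+2|\Ric|^2+2\theta R=-\tfrac n2\theta^2.
\end{align*}
As $(\Box+2\theta)\theta=\theta^2$, this proves the assertion for $\Omega_\theta$. Now add this formula to those of Lemmas \ref{lem-target} and \ref{lem-w}. Apart from the right-hand side of \eqref{identity}, the only remaining term is
\begin{align*}
\theta^2\big(-\tfrac n2+\tfrac12|A|^2+a\big).
\end{align*}
It vanishes by the definition of $a$.
\end{proof}

We will use the identity in the following scalar form.

\begin{cor}\label{cor-minimum}
Let $\varepsilon\ge0$, and suppose that $\alpha_\varepsilon=\alpha+\varepsilon g$ is positive definite. Then $z=\min_V(Z_\theta+\varepsilon\Omega_\theta)(V)$ is smooth and is attained along a smooth vector field $V_*$. Let $S=\nabla V_*-\Ric-\frac\theta2g$, and evaluate $U$ and $E$ at $V_*$. Then
\begin{align}\label{z-equation}
(\Box+2\theta)z=2|E|^2+2\langle\beta,H_\theta(U)\rangle+2\alpha_\varepsilon(Se_i,Se_i).
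\end{align}
\end{cor}

\begin{proof}
The function $Z_\theta+\varepsilon\Omega_\theta$ is a quadratic polynomial in $V$ with leading part $\alpha_\varepsilon$. Hence $z$ and $V_*$ are smooth, and
\begin{align}\label{square}
(Z_\theta+\varepsilon\Omega_\theta)(V)=z+\alpha_\varepsilon(V-V_*,V-V_*).
\end{align}
Fix a point. Choose a local vector field $V$ which, at this point, equals $V_*$ and satisfies \eqref{extension}. This is possible since we may prescribe $\nabla V$ and $\partial_tV$ there. At the point, the last term of \eqref{square} has time derivative $0$ and Laplacian $2\alpha_\varepsilon(Se_i,Se_i)$. Now apply Theorem \ref{theo-identity}.
\end{proof}

\section{The Harnack inequality}\label{section-inequality}

In this section, we prove Theorem \ref{theo-main} and Corollary \ref{cor-length}. We need the matrix Harnack inequality on the target, in the form proved in \cite{Br}.

\begin{theo}[Hamilton \cite{H1}, Brendle \cite{Br}]\label{theo-matrix}
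Let $(N,h(t))$, $t\in(s,T]$, be a complete Ricci flow which satisfies \eqref{PIC2} and has bounded curvature on compact time intervals. Then the tensor \eqref{H} with $\theta=\frac1{t-s}$ is nonnegative for every $U\in TN$.
\end{theo}

Since $\beta\ge0$, it follows that the right-hand side of \eqref{z-equation} is nonnegative.

The flows in Theorem \ref{theo-main} may be singular as $t\to0$. We therefore start at a time $s\in(0,T)$, and define for $t>s$
\begin{align}\label{ws}
\varphi_s(\cdot,t)=\int_s^tP_{r,t}\big[(r-s)b(\cdot,r)+a(\cdot,r)\big]\,dr,\qquad w_s=\frac{\varphi_s}{t-s}.
\end{align}

\begin{lem}\label{lem-potential}
Under the hypotheses of Theorem \ref{theo-main}, $\Lambda=\sup t\bar R$ is finite and $0\le w\le\frac n2+\Lambda$. The function $w_s$ solves \eqref{w-equation} with $\theta=\frac1{t-s}$. As $s\to0$, it converges locally smoothly to $w$. In particular, $w$ solves \eqref{w-equation} with $\theta=\frac1t$.
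\end{lem}

\begin{proof}
The trace of $H_{1/t}(0)$ is $\frac12(\partial_t\bar R+\bar R/t)$. By Theorem \ref{theo-matrix}, $t\bar R$ is nondecreasing in $t$, so $\Lambda\le T\sup\bar R(\cdot,T)<\infty$. Since $0\le\beta\le h^{-1}$ and $\bRic\ge0$, we have $0\le tb\le\Lambda$. We also have $0\le a\le\frac n2$. This gives the bounds for $w$.

The function $\varphi_s$ solves $\Box\varphi_s=(t-s)b+a$, which is equivalent to \eqref{w-equation} for $w_s$. The bounds above imply
\begin{align*}
|\varphi_s-tw|\le s\big(\tfrac n2+\Lambda\big)+s\Lambda\log\frac Ts.
\end{align*}
The right-hand side tends to $0$ as $s\to0$. Interior parabolic estimates improve this to locally smooth convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-main}]
Fix $s\in(0,T)$ and $\varepsilon\in(0,1)$. Put $\tau=t-s$ and $\theta=1/\tau$. Let $z$ be the function of Corollary \ref{cor-minimum} formed with $w_s$. By \eqref{z-equation} and Theorem \ref{theo-matrix},
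\begin{align}\label{super}
\Box(\tau^2z)\ge0\quad\text{on }M\times(s,T].
\end{align}

On $M\times[s,T]$, both curvature tensors and $dF$ are bounded together with all their derivatives. Hence so are $a$, $b$ and, by the standard derivative estimates for the heat equation, $\varphi_s$. Since $\varphi_s(\cdot,s)=0$, there is a constant $C$, depending on $s$, such that
\begin{align*}
|\varphi_s|+|d\varphi_s|\le C\tau,\qquad|\partial_t\varphi_s|\le C.
\end{align*}
Note that $\tau^2(2\dot w_s+\theta w_s)=2\tau\dot\varphi_s-\varphi_s$. Enlarging $C$, we obtain
\begin{align*}
\tau^2(Z_\theta+\varepsilon\Omega_\theta)(V)&\ge\varepsilon\tau^2|V|^2-C\tau^2|V|-C\tau,\\
\tau^2(Z_\theta+\varepsilon\Omega_\theta)(0)&\le C\tau.
\end{align*}
Thus $\tau^2z$ is bounded and tends to $0$ uniformly as $t\to s$. We apply the maximum principle for bounded functions on a complete Ricci flow with bounded curvature to \eqref{super}. It gives $z\ge0$.

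We have shown that $Z_\theta(V)+\varepsilon\Omega_\theta(V)\ge0$ for every $V$. Let $\varepsilon\to0$ and then $s\to0$. By Lemma \ref{lem-potential}, the limit is \eqref{harnack}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-length}]
Take $V=\gamma'$, so that $U=\bar\gamma'$. Then
\begin{align*}
\sqrt t\,Z(\gamma')=\sqrt t\big(|\gamma'|^2+R\big)-\sqrt t\big(|\bar\gamma'|^2+\bar R\big)+\frac d{dt}\Big(2\sqrt t\,w(\gamma(t),t)\Big).
\end{align*}
Integrating over $[t_1,t_2]$ gives the first inequality. The second follows from $0\le w\le\frac n2+\Lambda$. If $m=n$ and $\alpha\le\varepsilon g$, then $\beta\le\varepsilon h^{-1}$, because $\alpha$ and $\beta$ have the same eigenvalues. Hence $a\le\frac n2\varepsilon$ and $tb\le\varepsilon\Lambda$, so that $w\le\varepsilon(\frac n2+\Lambda)$.
\end{proof}

\section{The case of equality}\label{section-equality}

In this section, we prove Theorem \ref{theo-equality} and a converse.

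\begin{proof}[Proof of Theorem \ref{theo-equality}]
Since $\alpha>0$, we may apply Corollary \ref{cor-minimum} with $\varepsilon=0$ and $\theta=1/t$. The function $t^2z$ is a nonnegative supersolution of the heat equation, and it vanishes at $(x_1,t_1)$. By the strong maximum principle, it vanishes on $M\times(0,t_1]$. The three terms on the right-hand side of \eqref{z-equation} are nonnegative, so each of them vanishes there. In particular,
\begin{align}\label{soliton}
\nabla V_*=\Ric+\frac g{2t}.
\end{align}

It remains to show that $V_*$ is a gradient. By \eqref{soliton} and the Ricci identity, $\Ric(V_*)=\dv\Ric-\nabla R=-\frac12\nabla R$. Therefore,
\begin{align*}
\nabla\big(R+|V_*|^2\big)=-2\Ric(V_*)+2\Ric(V_*)+\frac{V_*}t=\frac{V_*}t.
\end{align*}
Hence $V_*=\nabla f$ for $f=t(R+|V_*|^2)$.
\end{proof}

Recall that the flow generated by an expanding gradient soliton carries a time-dependent function $f$ such that
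\begin{align}\label{expander}
\nabla^2f=\Ric+\frac g{2t},\qquad f=t\big(R+|\nabla f|^2\big),\qquad\partial_tf=-|\nabla f|^2.
\end{align}

\begin{prop}\label{prop-converse}
In Theorem \ref{theo-main}, suppose that $(M,g(t),f)$ and $(N,h(t),\bar f)$ both satisfy \eqref{expander}. Suppose that $F$ is self-similar, that is, $\partial_tF+dF(\nabla f)=\nabla\bar f\circ F$. If $\bar f\circ F-f$ is bounded, then $w=\bar f\circ F-f$ and $Z(\nabla f)\equiv0$.
\end{prop}

\begin{proof}
By \eqref{expander}, $\Box(tf)=-\frac n2$. By the same identity on $N$ and \eqref{boxchi},
\begin{align*}
\Box(t\bar f\circ F)=-\tfrac m2+tb+\tfrac12\tr_h\beta=tb-\tfrac12|A|^2.
\end{align*}
Thus $t(\bar f\circ F-f)$ and $tw$ both solve $\Box\varphi=tb+a$, and both are $O(t)$ uniformly. They agree by the maximum principle.

For $V=\nabla f$, we have $U=\nabla\bar f$. The last equation in \eqref{expander} gives $\dot w=0$. The second one then gives $tZ(\nabla f)=f-\bar f\circ F+w=0$.
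\end{proof}

For example, the proposition applies to the map from an expanding hyperbolic manifold to a point, which is a strict contraction.

\section{Proofs of Theorem \ref{theo-linearization}, Theorem \ref{theo-ancient} and Corollary \ref{cor-heat}}\label{section-final}

We begin with the linearization.

\begin{proof}[Proof of Theorem \ref{theo-linearization}]
Part (1) follows from Proposition \ref{prop-existence} and Theorem \ref{theo-main}.

For part (2), we use DeTurck's trick. For small $\varepsilon$, the flow $g(t)$ exists on $[0,T]$, the maps $F(\cdot,t)$ are diffeomorphisms, and $\hat g=F_*g$ solves the Ricci--DeTurck flow with background $h(t)$. This flow depends smoothly on $\varepsilon$, and its linearization at $h(t)$ is the Lichnerowicz heat equation. Hence $\hat g=h+\varepsilon k+O(\varepsilon^2)$.

Put $\hat w=w\circ F^{-1}$. Pushing forward by $F$, we have
\begin{align}\label{Zhat}
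Z=\hat g(U-Y,U-Y)-h(U,U)+R_{\hat g}-\bar R+2\big(\partial_t\hat w+d\hat w(U)\big)+\frac{\hat w}t.
\end{align}
Here $Y^l=\hat g^{ij}\big(\Gamma(h)-\Gamma(\hat g)\big)^l_{ij}$. In the rest of the proof, all operators are those of $h(t)$. Up to terms of order $\varepsilon^2$,
\begin{align*}
Y&=-\varepsilon\big(\dv k-\tfrac12\nabla\tr k\big),\\
R_{\hat g}-\bar R&=\varepsilon\big(\dv\dv k-\Delta\tr k-\langle\bRic,k\rangle\big),\\
tb+a&=\varepsilon\big(t\langle\bRic,k\rangle+\tfrac12\tr k\big).
\end{align*}
The trace of the Lichnerowicz heat equation is
\begin{align}\label{trace}
(\partial_t-\Delta)\tr k=2\langle\bRic,k\rangle.
\end{align}
Thus $(\partial_t-\Delta)(\frac t2\tr k)=t\langle\bRic,k\rangle+\frac12\tr k$, and therefore $\hat w=\frac\varepsilon2\tr k+O(\varepsilon^2)$. It follows that \eqref{Zhat} vanishes at $\varepsilon=0$, and that its derivative there is
\begin{align*}
&k(U,U)+2\dv k(U)-d\tr k(U)+\dv\dv k-\Delta\tr k-\langle\bRic,k\rangle\\
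&\qquad+\partial_t\tr k+d\tr k(U)+\frac{\tr k}{2t}.
\end{align*}
By \eqref{trace}, this is the left-hand side of \eqref{linear}.
\end{proof}

Next, we let the initial time tend to $-\infty$.

\begin{proof}[Proof of Theorem \ref{theo-ancient}]
For $s<0$, we apply Theorem \ref{theo-main} on $(s,0]$. The potential is the function $w_s$ of \eqref{ws}. Write $w_s=v_s+c_s$, where
\begin{align*}
v_s=\int_s^t\frac{r-s}{t-s}P_{r,t}[b(\cdot,r)]\,dr,\qquad c_s=\frac1{t-s}\int_s^tP_{r,t}[a(\cdot,r)]\,dr.
\end{align*}
With $\theta=\frac1{t-s}$, these functions satisfy $\Box v_s=b-\theta v_s$ and $\Box c_s=\theta(a-c_s)$.

As $s\to-\infty$, the functions $v_s$ increase to $w_\infty$. Since $w_\infty$ is locally bounded, the convergence is locally smooth and $\Box w_\infty=b$. Since $0\le c_s\le\frac n2$, a subsequence of $c_s$ converges locally smoothly to an ancient solution $c$ of the heat equation with $0\le c\le\frac n2$.

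We claim that $c$ is constant. By interior estimates, $\nabla c$ is bounded on compact time intervals. For $t\ge r$,
\begin{align*}
\Box\big(2(t-r)|\nabla c|^2+c^2\big)=-4(t-r)|\nabla^2c|^2\le0.
\end{align*}
The maximum principle gives $|\nabla c|^2\le\frac{n^2}{8(t-r)}$. Letting $r\to-\infty$, we get $\nabla c=0$, and then $\partial_tc=0$. This proves the claim. Since $\theta w_s\to0$ locally, \eqref{harnack} converges to \eqref{harnack-ancient}.

Suppose now that $F$ is strict and that equality holds at $(x_1,t_1)$. Letting $s\to-\infty$ in Theorem \ref{theo-matrix} gives $H_0(U)\ge0$. Apply Corollary \ref{cor-minimum} with $\theta=\varepsilon=0$ and $w=w_\infty$. As in the proof of Theorem \ref{theo-equality}, the strong maximum principle yields
\begin{align}\label{steady}
\nabla V_*=\Ric,\qquad E=0\qquad\text{on }M\times(-\infty,t_1].
\end{align}
Since $\nabla V_*$ is symmetric, $V_*$ is a gradient on the universal cover.
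\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-heat}]
By Shi's estimates and interior estimates for $\Box\,du=0$, the map $u:M\to\mathbb R$ is a contraction. Here $b=0$, so $w_\infty=0$. Taking $V=\lambda\nabla u$ in \eqref{harnack-ancient}, we get
\begin{align}\label{lambda}
\lambda^2|\nabla u|^2+R\ge\big(\lambda|\nabla u|^2+\Delta u\big)^2\quad\text{for all }\lambda\in\mathbb R.
\end{align}
Where $|\nabla u|=1$, this forces $\Delta u=0$, and \eqref{heat} holds. Where $|\nabla u|<1$, the minimizing vector is $V_*=\lambda\nabla u$ with
\begin{align*}
\lambda=\frac{\Delta u}{1-|\nabla u|^2}.
\end{align*}
For this choice $U=\lambda$, and \eqref{lambda} becomes $R\ge\lambda^2(1-|\nabla u|^2)$. This is \eqref{heat}.

In the case of equality, \eqref{steady} and \eqref{gradU} give $\nabla U=0$. Hence $\lambda$ is constant in space, and $\Ric=\nabla V_*=\lambda\nabla^2u$.

Conversely, on the flow of a steady gradient soliton we have $\partial_tf=-|\nabla f|^2$ and $\Delta f=R$. If $R+|\nabla f|^2=1$, then $u=f+t$ satisfies $\partial_tu=\Delta u=R=1-|\nabla u|^2$. Thus equality holds in \eqref{heat}.
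\end{proof}

\appendix

\section{Existence of contractions}

The following comparison principle goes back to Bamler and Brendle \cite{BB} and Lee and Tam \cite{LT}; see also \cite[Lemma 3.2]{FLS}. We include the short proof.

\begin{prop}\label{prop-existence}
Let $(M,g(t))$ and $(N,h(t))$, $t\in[0,T]$, be Ricci flows on closed manifolds, and suppose that $h(t)$ has nonnegative sectional curvature. Let $F_0:M\to N$ be smooth with $F_0^*h(0)\le g(0)$. Then the harmonic map heat flow starting at $F_0$ exists on $[0,T]$ and is a contraction.
\end{prop}

\begin{proof}
The flow exists for a short time. Let $\mu(x,t)$ be the largest eigenvalue of $F^*h$ with respect to $g$, so that $\beta\ge(1-\mu)h^{-1}$. At a given point, take a unit eigenvector $X$ for $\mu$. Extend it to a unit vector field with $\nabla X=0$ and $D_tX=\Delta X=0$ at that point. The proof of \eqref{boxA} did not use the Lipschitz bound. Since the sectional curvature of $h$ is nonnegative and bounded, we obtain
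\begin{align*}
\Box|AX|^2\le-2\langle\mathcal R(AX),AX\rangle\le C\mu(\mu-1)_+.
\end{align*}
Hence $\Box\mu\le C\mu(\mu-1)_+$ in the barrier sense. By the maximum principle, $\mu\le1$ as long as the flow exists. A bound on $dF$ gives bounds on all its derivatives, so the flow extends to $[0,T]$.
\end{proof}

\end{document}
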